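\documentclass[a4paper,11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Arg}{Arg}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Ellipticity and quasiregular ellipticity]{Closed elliptic manifolds which are not quasiregularly elliptic}
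\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in every sufficiently large dimension $n$, there is a closed $n$-manifold which receives a Lipschitz map of positive asymptotic degree from $\R^n$, but no non-constant quasiregular map. Thus Gromov's two notions of ellipticity differ for closed manifolds, which answers a question of Manin and Prywes. The new obstruction concerns abelian covers: if $X$ is a closed $m$-manifold and $X\times\bT^N$ is quasiregularly elliptic for a large $N$, then a connected $\Z^r$-cover of $X$ has no real cohomology above degree $m-r$. The proof compares conformally invariant norms of pulled-back forms with the local degree of the map.
\end{abstract}

\subjclass[2020]{Primary 30C65; Secondary 53C23, 57R19}
\keywords{Quasiregular ellipticity, elliptic manifolds, asymptotic degree, conformally invariant norms}

\maketitle

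\section{Introduction}

A closed, connected, oriented Riemannian $n$-manifold $M$, $n\ge 2$, is \emph{elliptic} in the sense of Gromov \cite[2.41]{Gromov} if there is a Lipschitz map $f\colon\R^n\to M$ of positive asymptotic degree, that is,
\[
	\limsup_{R\to\infty}R^{-n}\int_{B(0,R)}f^*\vol_M>0.
\]
It is \emph{quasiregularly elliptic} if there is a non-constant continuous map $f\in W^{1,n}_\loc(\R^n,M)$ which is \emph{$K$-quasiregular} for some $K\ge1$, that is,
\[
	|Df|^n\le KJ_f\quad\text{a.e.\ in }\R^n.
\]
Neither property depends on the metric of $M$. Gromov suggested that a quasiregular map might be obtained by optimizing among Lipschitz maps of positive asymptotic degree \cite[p.~67]{Gromov}. Manin and Prywes \cite{MP} showed that the two notions differ for open manifolds. They ask whether the notions agree for closed manifolds and, in particular, whether closed elliptic manifolds are quasiregularly elliptic. We prove that the answer is negative.

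\begin{thm}\label{thm:main}
	For every $n\ge 10^5$ there is a closed, connected, oriented smooth $n$-manifold which is elliptic but not quasiregularly elliptic.
\end{thm}

The theorem combines an obstruction with a construction. The obstruction is a vanishing theorem for the cohomology of abelian covers.

\begin{thm}\label{thm:vanishing}
	Let $X$ be a closed, connected, oriented $m$-manifold, and let $\hat X\to X$ be a connected regular covering with deck group $\Z^r$, where $1\le r\le m$. Suppose that $X\times\bT^N$ is quasiregularly elliptic for some $N\ge 20m^2(m+2)$. Then
	\[
		H^k(\hat X;\R)=0\quad\text{for all }k>m-r.
	\]
\end{thm}

The range of $k$ is sharp. Indeed, for $q\ge2$ and $X=\bT^r\times\bS^q$, every product $X\times\bT^N$ has a piecewise linear branched covering by a torus, while $H^q(\R^r\times\bS^q;\R)\ne0$. The construction shows that elliptic manifolds do not obey this restriction.

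\begin{thm}\label{thm:example}
	There is a closed, connected, oriented $15$-manifold $X$ with $\pi_1(X)=\Z^{12}$, whose universal cover $\hat X$ has $H^7(\hat X;\R)\neq0$, and for which $X\times\bT^N$ is elliptic for every $N\ge0$.
\end{thm}

Since $7>15-12$ and $20\cdot15^2\cdot17=76500$, these two results give Theorem \ref{thm:main} with $M=X\times\bT^{n-15}$. We have not tried to optimize the dimension. We do not know the least dimension in which the two notions differ, or whether they differ for simply connected manifolds.

\subsection*{Known obstructions}

The previously known obstructions to the two properties run in parallel. If a closed $n$-manifold $M$ has either of them, then $\pi_1(M)$ has polynomial growth of order at most $n$, by Gromov \cite{Gromov} and Varopoulos \cite{VSC}. Moreover, $H^*(M;\R)$ embeds as a ring into $\wedge^*\R^n$. This is due to Berdnikov, Guth, and Manin \cite{BGM} for elliptic manifolds. For quasiregularly elliptic manifolds it is due to Heikkil\"a and Pankka \cite{HP}, following Bonk and Heinonen \cite{BH} and Prywes \cite{Prywes}. Manin and Prywes deduce that in both cases $\pi_1(M)$ is virtually abelian. They also show that the two topological classifications agree in dimensions at most four; see \cite{MP} and the references there.

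The closest relative of Theorem \ref{thm:vanishing} is the case of maximal growth. If $\pi_1(M)$ is virtually $\Z^n$, then the universal cover of $M$ is contractible when $M$ is elliptic \cite[2.45]{Gromov}, and rationally acyclic when $M$ is quasiregularly elliptic; see Luisto--Pankka \cite{LP} and the comment on that paper in \cite{MP}. Theorem \ref{thm:vanishing} reaches fundamental groups of smaller rank, and there the parallel ends.

\subsection*{An application: homology and the fundamental group}

The failure of quasiregular ellipticity in our examples cannot be seen from their cohomology rings and fundamental groups.

\begin{cor}\label{cor:homology}
	For every $n\ge10^5$ there is a map $M\to M'$ of closed elliptic $n$-manifolds which induces isomorphisms on the fundamental group and on integral homology, and for which $M'$ is quasiregularly elliptic but $M$ is not.
\end{cor}

Here $M'=\bT^{n-3}\times\bS^3$; the verification is in Section \ref{sect:homology}.

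\subsection*{Outline of the proofs}

The proof of Theorem \ref{thm:vanishing} uses conformally invariant norms of forms, as in Kangasniemi and Pankka \cite{KP}. For a $K$-quasiregular map of degree $d$ between closed manifolds, they bound pulled-back $k$-forms from above in the conformally invariant $L^{n/k}$-norm, and pulled-back classes from below by the transfer identity $f_*f^*=d\cdot\id$. The constants do not depend on $d$, so the exponents in the two bounds must match as $d\to\infty$. We make an analogous comparison for a map of infinite degree, restricted to large balls.

Let $q=m-r$, and lift $f$ to $\hat X\times\R^N$. A suitable ball whose image has diameter $T$ covers the points of its image about $T^q$ times on average. Let $\omega$ be a closed $k$-form on $\hat X$ which is not exact, and let $\zeta$ be a closed compactly supported form on $\hat X\times\R^N$ which pairs with $\omega$ to $1$. Over such a ball, the pull-backs of $\omega$ and $\zeta$ pair to at least $cT^q$. On the other hand, the pull-back of $\zeta$ lives on a thickened fiber of a map $\R^n\to\R^{n-q}$, and norm estimates suggest that this fiber is $q$-dimensional. If $k>q$, the pull-back of $\omega$ should then have a primitive on the fiber which depends only on local data. The pairing would be a boundary term, of size $o(T^q)$.

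The difficulty is that the estimates measure the fiber in the units of the target, whereas the primitive is built in the Euclidean geometry of the domain. The two geometries disagree at points where $f$ is much slower than it is nearby. In Section \ref{sect:fiber} we use the torus factor to move the fiber off these points, one scale at a time. The possibility of doing so is reminiscent of Martio's theorem that the local index of a quasiregular map cannot be large on a whole continuum \cite{Martio}. The last step, in Section \ref{sect:vanishing}, is a form of the principle of Federer--Fleming and Gromov that sets of small volume have small width; cf.\ \cite{Guth}.

The manifold in Theorem \ref{thm:example} is a mapping torus with hyperbolic monodromy. Outside a standard piece $\bT^{12}\times\bB^3$, it has self-maps with polynomial Lipschitz constants which multiply the attaching class by exponentially large numbers. This is the distortion of homotopy groups by the fundamental group; cf.\ \cite{Manin}. It allows us to use many copies of the standard piece and to carry the accumulated attaching classes to infinity in thin channels. The self-similar scheme is modeled on those of \cite{BM,BGM}.

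\section{Preliminaries}

We write $\bT^N=\R^N/\Z^N$, and $\lambda B$ for the concentric dilation of a ball $B$. Compact polyhedra are Lipschitz neighborhood retracts. Hence continuous maps and homotopies between them may be taken Lipschitz, relative to any subpolyhedron on which they already are. We use this without comment.

\subsection{Quasiregular mappings and Sobolev forms}

Let $h$ be a continuous $W^{1,n}_\loc$-map from $\R^n$ to a manifold, and let $\omega$ be a smooth $k$-form on the target, $1\le k<n$. Then $h^*\omega\in L^{n/k}_\loc$, and $dh^*\omega=h^*d\omega$ in the weak sense, as is seen by local smooth approximation of $h$. If $f$ is a $K$-quasiregular map into an $n$-manifold, then
\begin{equation}\label{eq:pullback}
	|f^*\omega|\le C(n,K)\,(|\omega|\circ f)\,J_f^{k/n}\quad\text{a.e.};
\end{equation}
see \cite[Section 2.2]{KP}. By Reshetnyak's theorem, non-constant quasiregular maps are open \cite{Rickman}.

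We also use the Sobolev embedding on spheres. If $u\in W^{1,n}_\loc(\R^n,\R^d)$ is continuous and $x\in\R^n$, then for almost every $\varrho>0$
\begin{equation}\label{eq:sphere}
	\bigl(\diam u(\partial B(x,\varrho))\bigr)^n\le C\varrho\int_{\partial B(x,\varrho)}|Du|^n.
\end{equation}

\subsection{Nets and random choices}

Let $\rho\colon\R^n\to(0,1]$ be $1$-Lipschitz. A set is \emph{$\rho$-separated} if its distinct points satisfy $|x-x'|\ge\min\{\rho(x),\rho(x')\}/100$. A \emph{$\rho$-net} of a compact set $S$ is a finite $\rho$-separated subset $\{x_a\}\subset S$ for which the balls
\[
	B_a=B(x_a,s_a),\qquad s_a=\rho(x_a)/100,
\]
cover $S$. A net is obtained by repeatedly choosing a point which is not yet covered. On $20B_a$ we have $4/5\le\rho/\rho(x_a)\le6/5$. Thus each $20B_a$ meets at most $C(n)$ of the balls $20B_b$.

\begin{lemma}\label{lem:LLL}
	Let $B_a$ be the balls of a net and $\sX_a$ independent random variables. For each $a$, let $\cE_a$ be an event determined by the variables $\sX_b$ with $3B_b\cap B_a\ne\emptyset$. There is $p(n)>0$ such that, if all these events have probability at most $p(n)$, then with positive probability none of them occurs.
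\end{lemma}

\begin{proof}
	If $\cE_a$ and $\cE_{a'}$ share a variable, then $20B_a$ meets $20B_{a'}$. So each event is independent of the family of all but $C(n)$ of the others. The claim is now the Lov\'asz local lemma \cite[Chapter 5]{AS}.
\end{proof}

\section{Multiplicity estimates}\label{sect:multiplicity}

In Sections \ref{sect:multiplicity}--\ref{sect:vanishing}, the data $X,\hat X,m,r,N$ are as in Theorem \ref{thm:vanishing}. We set $M=X\times\bT^N$, $n=m+N$, and $q=m-r$. We give $X$ a metric of volume one and $M$ the product metric.

Let $f\colon\R^n\to M$ be a non-constant $K$-quasiregular map, and write $J=J_f$. Let $\hat f=(g,w)$ be a lift of $f$ to $\hat M=\hat X\times\R^N$. Fix a smooth map $v\colon\hat X\to\R^r$ with $v(y\cdot p)=v(p)+y$ for $y\in\Z^r$; such a map is proper. Set
\[
	U=v\times\id\colon\hat M\to\R^{n-q},\qquad u=U\circ\hat f=(v\circ g,w).
\]
Then $|Du|^n\le CJ$. Here and below, $C$ and $c$ are positive constants depending on $M$, $K$, and the fixed auxiliary maps and forms. They do not change if we precompose $\hat f$ with an orientation-preserving similarity, or postcompose it with a deck transformation or a translation of $\R^N$.

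We fix the exponents
\[
	\gamma=n-q-\tfrac18,\qquad\alpha=q+\tfrac14,\qquad\beta=1-\frac1{4m},\qquad\theta=\frac1{4(m+2)}.
\]
Note that $N\le\gamma\le n$, $\alpha\le m$, $\beta\ge3/4$, and $\theta\le1/12$. The hypothesis on $N$ enters through the inequality
\begin{equation}\label{eq:N}
	\frac\alpha\theta+\beta n-N\le4m(m+2)+m-\frac N{4m}\le-2.
\end{equation}
Since $q+1\le m$, we also have
\begin{equation}\label{eq:k}
	k\beta-\alpha\ge\tfrac12\quad\text{for every integer }k>q.
\end{equation}

\begin{lemma}\label{lem:max}
	For every ball $B$, we have $\diam u(\overline B)\le C(1+\diam u(\partial B))$.
\end{lemma}

\begin{proof}
	Let $x\in B$, and let $e$ be a standard generator of $\Z^{n-q}$ or its negative. Join $p=\hat f(x)$ to $e\cdot p$ by a path of length at most $C$. The translates of this path form a ray which tends to infinity and on which $\langle U,e\rangle\ge\langle u(x),e\rangle-C$. The ray meets the boundary of the compact set $\hat f(\overline B)$. As $\hat f$ is open, this boundary lies in $\hat f(\partial B)$. Hence $\langle u(x),e\rangle\le\max_{\partial B}\langle u,e\rangle+C$.
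\end{proof}

\begin{lemma}\label{lem:caccioppoli}
	There is $t_*\ge1$ such that, for $t\ge t_*$, $y\in\R^{n-q}$, and non-negative $\phi\in C_0^\infty(\R^n)$,
	\[
		\int\phi^n(t+|u-y|)^{-\gamma}J\le C\int|\nabla\phi|^n(t+|u-y|)^{n-\gamma}.
	\]
\end{lemma}

\begin{proof}
	The forms $dU_l$ descend to $M$, and their classes are linearly independent because $\hat M$ is connected. By Poincar\'e duality, there are closed $(n-1)$-forms $\vartheta_i$ and $(n-1)$-forms $\kappa_{li}$ on $M$ with
	\[
		dU_l\wedge\vartheta_i=\delta_{li}\vol_M+d\kappa_{li}.
	\]
	On $\R^{n-q}$, let $b(a)=(t^2+|a-y|^2)^{1/2}$ and $V(a)=b(a)^{-\gamma}(a-y)$. Then $\operatorname{div}V\ge(n-q-\gamma)b^{-\gamma}=b^{-\gamma}/8$, and $|D^iV|\le Cb^{1-\gamma-i}$ for $i=0,1,2$. The form
	\[
		\Theta=\sum_iV_i(U)\,\vartheta_i-\sum_{l,i}(\partial_lV_i)(U)\,\kappa_{li}
	\]
	on $\hat M$ satisfies $|\Theta|\le Cb(U)^{1-\gamma}$ and
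	\[
		d\Theta=\bigl((\operatorname{div}V)(U)+O(b(U)^{-\gamma-1})\bigr)\vol_M.
	\]
	For large $t$ this gives $d\Theta\ge\frac1{16}b(U)^{-\gamma}\vol_M$. Integration by parts and \eqref{eq:pullback} yield
	\[
		\int\phi^nb(u)^{-\gamma}J\le C\int\phi^{n-1}|\nabla\phi|\,b(u)^{1-\gamma}J^{(n-1)/n},
	\]
	and H\"older's inequality finishes the proof.
\end{proof}

Let $B$ be a ball and $t_*\le t\le T$. Lemma \ref{lem:caccioppoli} shows that
\begin{equation}\label{eq:weighted}
	\int_B(t+|u-y|)^{-\gamma}J\le CT^{n-\gamma}\quad\text{if }|u-y|\le2T\text{ on }2B.
\end{equation}
Consequently, if $\diam u(2B)\le T$, then for every $y\in\R^{n-q}$
\begin{equation}\label{eq:fiber}
	\int_{B\cap\{|u-y|\le t\}}J\le Ct^\gamma T^{n-\gamma},\qquad\int_BJ\le CT^n.
\end{equation}

We measure the speed of $f$ by the radius functions
\[
	\rho_t(x)=\sup\{\varrho\le1:\diam u(B(x,\varrho))\le t\},\qquad t>0.
\]
They are positive and $1$-Lipschitz. The image under $u$ of $\overline B(x,\rho_t(x))$ has diameter at most $t$, with equality if $\rho_t(x)<1$. The next lemma says that fibers of $u$ are at most $\alpha$-dimensional when counted in such balls. It needs no doubling hypothesis on $J$.

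\begin{lemma}\label{lem:count}
	After increasing $t_*$, the following holds for $t_*\le t\le T$. Let $B$ be a ball of radius $s\le1$ with $\diam u(10B)\le T$. Let $Z\subset B$ be a $\rho_t$-separated set with $\diam u(Z)\le10t$ and $\rho_t\le s/2$ on $Z$. Then
	\[
		\#Z\le C(T/t)^\alpha.
	\]
\end{lemma}

\begin{proof}
	Suppose first that $\rho_t(x)<1$, $|u(x)-y|\le10t$, and $\varrho\ge\rho_t(x)$. Let $\Delta=\diam u(\partial B(x,\varrho))$. If $t_*$ is large, Lemma \ref{lem:max} gives
	\[
		t\le\diam u(\overline B(x,\varrho))\le C\Delta.
	\]
	Thus $t+|u-y|\le C\Delta$ on $\partial B(x,\varrho)$. By \eqref{eq:sphere}, for almost every such $\varrho$,
	\[
		\varrho\int_{\partial B(x,\varrho)}(t+|u-y|)^{-\gamma}J\ge c\Delta^{n-\gamma}\ge ct^{n-\gamma}.
	\]
	Integrating, we get for $\varrho>\rho_t(x)$
	\begin{equation}\label{eq:lower}
		\int_{B(x,\varrho)}(t+|u-y|)^{-\gamma}J\ge ct^{n-\gamma}\log\frac{\varrho}{\rho_t(x)}.
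	\end{equation}

	We claim that $\rho_{2t}\le C\rho_t$ for all $t\ge t_*$. If $\rho_{2t}(x)\le2\rho_t(x)$ there is nothing to prove. Otherwise, compare \eqref{eq:lower} and \eqref{eq:weighted}, with $y=u(x)$ and $\varrho=\rho_{2t}(x)/2$.

	Since $\rho_T\ge s$ on $B$, the claim shows that $\rho_t\ge c(t/T)^Cs$ on $Z$. So the values of $\rho_t$ on $Z$ lie in at most $C(1+\log(T/t))$ dyadic intervals. For the points $x\in Z$ belonging to one interval, the balls $B(x,2\rho_t(x))\subset2B$ have bounded overlap. Fix $y\in u(Z)$. By \eqref{eq:lower} for these balls and \eqref{eq:weighted} for $2B$, there are at most $C(T/t)^{n-\gamma}$ such points. As $n-\gamma=\alpha-\frac18$, the lemma follows.
\end{proof}

The following selection of balls is Rickman's hunting argument; cf.\ \cite{BPC}.

\begin{lemma}\label{lem:hunting}
	There are balls $B$ for which $T=\diam u(10B)$ is arbitrarily large and $\int_BJ\ge cT^n$.
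\end{lemma}

\begin{proof}
	Write $\mu(B)=\int_BJ$. Suppose that $\mu(\R^n)<\infty$. Then \eqref{eq:sphere} and Lemma \ref{lem:max} show that $u$ is bounded. Lemma \ref{lem:caccioppoli}, applied to cut-off functions which exhaust $\R^n$ and satisfy $\int|\nabla\phi|^n\to0$, then gives $J=0$. This is impossible, so $\mu(\R^n)=\infty$.

	Every ball $20B$ is covered by $C_n$ balls centered in $20B$ and having half the radius of $B$. If $\mu(20B)>2C_n\mu(B)$, one of them has measure at least $2\mu(B)$. Starting from any ball of positive measure, this replacement cannot be repeated indefinitely, since the balls stay in a bounded set. Hence there are balls with $\mu(B)$ arbitrarily large and $\mu(20B)\le2C_n\mu(B)$. For these, \eqref{eq:sphere} and Lemma \ref{lem:max} give $T^n\le C(1+\mu(20B))\le C\mu(B)$. By \eqref{eq:fiber}, $T\to\infty$ as $\mu(B)\to\infty$.
\end{proof}

\section{Perturbed fibers}\label{sect:fiber}

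Fix a compactly supported $m$-form $\Omega$ on $\hat X$ with integral one, and a constant $C_0$ with $|v|\le C_0$ on its support. Let $\psi$ be a non-negative $N$-form on $\R^N$ with integral one, supported in the unit ball.

Take a ball from Lemma \ref{lem:hunting}. After a similarity, it is $B(0,1)$. Let $S_0=\overline B(0,2)$, and fix a non-negative $\phi\in C_0^\infty(B(0,2))$ which equals $1$ on $B(0,1)$. For a continuous $h\in W^{1,n}_\loc(\R^n,\R^N)$, set
\[
	I(h)=\int\phi\,g^*\Omega\wedge h^*\psi.
\]

Let $t_{\min}\ge\max\{t_*,C_0\}$ be a large constant. It is chosen after the constants that do not depend on it, and $T$ is taken large after it. Let
\[
	t_j=T^{\theta^j},\qquad\rho_j=\rho_{t_j},\qquad\delta_j=(t_j/t_{j-1})^\beta,
\]
and let $j_*$ be the last index with $t_j\ge t_{\min}$. We have $2\le j_*\le C\log\log T$, and $\delta_j\le1/100$ for $1\le j\le j_*$. Also $\rho_0=1$ on $S_0$. The points to be avoided at the $j$th scale are those of
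\[
	\cB_j=\{x\in S_0:\rho_j(x)>\delta_j\rho_{j-1}(x)\}.
\]

\subsection{The initial fiber}

We first prove the lower bound for the local degree.

\begin{lemma}\label{lem:initial}
	After composing $\hat f$ with a deck transformation of $\hat X$ and a translation of $\R^N$, we have
	\[
		I(w/t_1)\ge cT^q\qquad\text{and}\qquad|w|>4t_1\ \text{on }\cB_1.
	\]
\end{lemma}

\begin{proof}
	For $y\in\Z^r$ and $a\in\R^N$, let $I_{y,a}$ be the value of $I(w/t_1)$ when $(g,w)$ is replaced by $(y\cdot g,w+a)$. This replacement does not change $J$ or the functions $\rho_t$. The sum of the translates of $\Omega$ descends to a form $\vol_X+d\kappa$ on $X$. Writing $dw=dw^1\wedge\dots\wedge dw^N$, we get from \eqref{eq:fiber}
	\begin{align*}
		\sum_y\int_{\R^N}I_{y,a}\,da&=\int\phi\,g^*(\vol_X+d\kappa)\wedge dw\\
		&\ge\int\phi J-C\int|\nabla\phi|J^{(n-1)/n}\ge cT^n.
	\end{align*}
	Only $CT^r$ values of $y$, and a set of values of $a$ of measure at most $CT^N$, contribute. By \eqref{eq:fiber} and $t_1^m\le T^{1/4}$,
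	\[
		|I_{y,a}|\le Ct_1^{\gamma-N}T^{n-\gamma}\le CT^{q+3/8}.
	\]

	The set $\cB_1$ is covered by $C\delta_1^{-n}$ balls of radius $\delta_1$ centered in $\cB_1$. The image of each under $w$ has diameter at most $t_1$. So the set of those $a$ for which $|w+a|\le4t_1$ somewhere on $\cB_1$ has measure at most
	\[
		C\delta_1^{-n}t_1^N=CT^N(T/t_1)^{\beta n-N}\le CT^{N-1},
	\]
	by \eqref{eq:N}. These $a$ contribute at most $CT^{n-5/8}$ to the sum above. Hence some other pair $(y,a)$ has $I_{y,a}\ge cT^{n-r-N}=cT^q$.
\end{proof}

\subsection{The perturbations}

From now on, $\hat f$ is normalized as in Lemma \ref{lem:initial}. Given smooth maps $\xi_i\colon\R^n\to\R^N$, we write, for $j\ge1$,
\[
	w_j=w+\xi_1+\dots+\xi_{j-1},\qquad S_j=\{x\in S_0:|(v\circ g,w_j)(x)|\le4t_j\}.
\]

\begin{prop}\label{prop:fiber}
	There are $\xi_1,\dots,\xi_{j_*-1}$ with $|\xi_i|\le t_i$ such that the following hold for $1\le j\le j_*$.
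	\begin{enumerate}
		\item[(a)] $S_j\subset S_{j-1}$, and $\rho_j\le(t_j/t_i)^\beta\rho_i$ on $S_j$ for $0\le i\le j$.
		\item[(b)] If $j<j_*$ and $x\in S_j$, then $\sum_{i\le j}|D\xi_i|\le1/\rho_j(x)$ on $B(x,\rho_j(x))$.
		\item[(c)] If $x\in S_{j-1}$, then every $\rho_j$-separated subset of $S_j\cap B(x,\rho_{j-1}(x)/10)$ has at most $C(t_{j-1}/t_j)^\alpha$ points.
	\end{enumerate}
\end{prop}

\begin{proof}
	We choose the maps successively so that
	\begin{equation}\label{eq:induction}
		|\xi_i|\le t_i,\qquad|D\xi_i|\le C(n)\,t_i/\rho_{i-1},\qquad S_{i+1}\cap\cB_{i+1}=\emptyset.
	\end{equation}
	Lemma \ref{lem:initial} gives $S_1\cap\cB_1=\emptyset$. Suppose that $\xi_1,\dots,\xi_{j-1}$ have been chosen. We first check (a)--(c) for the index $j$.

	The sets $S_i$ are nested since $4t_{i+1}+t_i\le4t_i$, and so (a) holds.

	Let $\xi_j$ be any map obeying the two inequalities in \eqref{eq:induction}, and let $x\in S_j$. By (a), on $B(x,\rho_j(x))$ we have $\rho_{i-1}\ge\rho_{i-1}(x)/2$ for $1\le i\le j$. Therefore, on this ball,
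	\[
		\rho_j(x)\sum_{i\le j}|D\xi_i|\le C\sum_{i\le j}t_i\Bigl(\frac{t_j}{t_{i-1}}\Bigr)^\beta\le Ct_j\sum_{i\le j}t_{i-1}^{-2/3}\le Ct_j^{-7}\le1,
	\]
	where we used $\beta-\theta\ge2/3$ and $t_{j-1}\ge t_j^{12}$. So (b) holds for every such $\xi_j$.

	For (c), let $B=B(x,\rho_{j-1}(x)/10)$. By (b) for the index $j-1$, the map $w_j-w$ varies by at most $2$ on $B$; for $j=1$ it vanishes. Hence $\diam u(S_j\cap B)\le10t_j$. Also $\rho_j\le\delta_j\rho_{j-1}\le\rho_{j-1}(x)/20$ on $S_j\cap B$. Lemma \ref{lem:count}, applied with $t_j$ and $t_{j-1}$, gives (c).

	Suppose now that $j<j_*$. Let $\{x_a\}$ be a $\rho_{j-1}$-net of $S_j$. Choose $\chi_a\in C_0^\infty(3B_a)$ with $0\le\chi_a\le1$, $\chi_a=1$ on $2B_a$, and $|\nabla\chi_a|\le2/s_a$. Set
	\[
		\xi_j=\sum_a\chi_a\sX_a,
	\]
	where the $\sX_a$ are independent and uniformly distributed in $B(0,c(n)t_j)\subset\R^N$. For a small $c(n)$, the two inequalities in \eqref{eq:induction} always hold.

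	Fix $a$. By (c), the set $S_j\cap\overline B_a$ has a $\rho_j$-net with at most $C(t_{j-1}/t_j)^\alpha$ points $x'$. In each ball $B(x',\rho_j(x')/100)$, choose a maximal set of points of $S_j\cap B_a\cap\cB_{j+1}$ at mutual distances at least $\delta_{j+1}\rho_j(x')/2$. Let $Z_a$ be the union of these sets. Then
	\[
		\#Z_a\le C(t_{j-1}/t_j)^\alpha\delta_{j+1}^{-n}.
	\]
	Since $Z_a\subset\cB_{j+1}$, every $x\in S_j\cap B_a\cap\cB_{j+1}$ lies in $B(z,\rho_{j+1}(z))$ for some $z\in Z_a$. Then $|w_{j+1}(x)-w_{j+1}(z)|\le t_{j+1}+1$, by (b).

	Let $\cE_a$ be the event that $|w_{j+1}(z)|\le6t_{j+1}$ for some $z\in Z_a$. If no $\cE_a$ occurs, then $S_{j+1}\cap\cB_{j+1}=\emptyset$. Put $L=t_j/t_{j+1}$, so that $t_{j-1}/t_j=L^{1/\theta}$ and $\delta_{j+1}=L^{-\beta}$. As $\chi_a=1$ on $Z_a$, conditioning on the variables other than $\sX_a$ and using \eqref{eq:N} gives
	\[
		\mathbb P(\cE_a)\le C\,\#Z_a\,L^{-N}\le CL^{\alpha/\theta+\beta n-N}\le CL^{-2}.
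	\]
	Since $L\ge t_{\min}$, Lemma \ref{lem:LLL} provides $\xi_j$ when $t_{\min}$ is large.
\end{proof}

Iterating (c) and using $j_*\le C\log\log T$, we obtain for every $\rho_j$-separated set $Z\subset S_j$
\begin{equation}\label{eq:total}
	\#Z\le(\log T)^CT^\alpha.
\end{equation}
By (a) and $\alpha-\beta\le q-\frac12$, it follows that
\begin{equation}\label{eq:radii}
	\sum_{x\in Z}\rho_j(x)\le(\log T)^C\,T^{q-1/2}\,t_j.
\end{equation}

\section{Vanishing of cohomology}\label{sect:vanishing}

In this section we prove Theorem \ref{thm:vanishing}. We first show that the perturbations do not destroy the lower bound of Lemma \ref{lem:initial}.

\begin{lemma}\label{lem:degree}
	For large $T$, we have $I(w_{j_*}/t_{j_*})\ge cT^q$.
\end{lemma}

\begin{proof}
	Let $1\le j<j_*$. For $\tau\in[0,1]$, set
	\[
		t(\tau)=(1-\tau)t_j+\tau t_{j+1},\qquad h_\tau=(w_j+\tau\xi_j)/t(\tau).
	\]
	Let $\Theta_\tau=\psi_{h_\tau}(\partial_\tau h_\tau,Dh_\tau\,\cdot,\dots,Dh_\tau\,\cdot)$ be the $(N-1)$-form in the homotopy formula, so that $\partial_\tau h_\tau^*\psi=d\Theta_\tau$. As $g^*\Omega$ is weakly closed,
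	\[
		|I(h_1)-I(h_0)|\le\int_0^1\Bigl|\int d\phi\wedge g^*\Omega\wedge\Theta_\tau\Bigr|\,d\tau.
	\]
	To justify this, mollify $w$; the forms $h_\tau^*\psi$ and $\Theta_\tau$ then converge in $L^{n/N}_\loc$ and $L^{n/(N-1)}_\loc$, respectively.

	The integrand vanishes outside the set
	\[
		S(\tau)=\{x\in S_0:|v(g(x))|\le C_0,\ |h_\tau(x)|\le1\}\subset S_j.
	\]
	On this set $|\partial_\tau h_\tau|\le2t_j/t(\tau)$. So the integrand is bounded by
	\[
		Ct_j\,t(\tau)^{-N}G^{n-1},\qquad\text{where }G=J^{1/n}+\sum_{i\le j}|D\xi_i|.
	\]

	Let $B_a$ be a ball of a $\rho_j$-net of $S_j$. By Proposition \ref{prop:fiber}(b), the set $u(S(\tau)\cap B_a)$ has diameter at most $Ct(\tau)$. Moreover $\diam u(2B_a)\le t_j$. Thus \eqref{eq:fiber}, Proposition \ref{prop:fiber}(b), and $\gamma\ge N$ give
	\[
		\int_{S(\tau)\cap B_a}G^n\le Ct(\tau)^\gamma t_j^{n-\gamma}+C\le Ct(\tau)^Nt_j^m.
	\]
	By H\"older's inequality, $\int_{S(\tau)\cap B_a}G^{n-1}\le Cs_at(\tau)^Nt_j^m$. We sum over $a$, and use \eqref{eq:radii} and $t_j^{m+2}\le t_1^{m+2}=T^{1/4}$, to get
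	\[
		|I(w_{j+1}/t_{j+1})-I(w_j/t_j)|\le(\log T)^C\,T^{q-1/4}.
	\]
	There are at most $C\log\log T$ indices $j$, so the claim follows from Lemma \ref{lem:initial}.
\end{proof}

In the rest of this section $j=j_*$ and $\rho=\rho_{j-1}$, and $\{x_a\}$ is a $\rho$-net of $S_j$. The numbers $t_j$, $t_{j-1}$, and $\delta_j^{-1}$ are bounded in terms of $t_{\min}$. We write $C'$ for constants which may depend on $t_{\min}$, but not on $T$.

\begin{lemma}\label{lem:primitive}
	Let $q<k\le m$. Let $\lambda\in L^{n/k}_\loc$ and $\zeta\in L^{n/(n-k)}_\loc$ be weakly closed forms on $\R^n$ of degrees $k$ and $n-k$. If $\zeta$ vanishes on $S_0\setminus S_j$, then
	\[
		\Bigl|\int\phi\,\lambda\wedge\zeta\Bigr|\le C'\sum_as_a\norm{\lambda}_{L^{n/k}(20B_a)}\norm{\zeta}_{L^{n/(n-k)}(B_a)}.
	\]
\end{lemma}

\begin{proof}
	\emph{Step 1: a partition of unity of multiplicity $k$.} We use randomly shifted distance functions, a device known from graph decompositions; see e.g.\ \cite{MPX}. Let $\sX_a$ be independent and uniform in $[0,1]$, write $\delta=\delta_j$, and set
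	\[
		h_a(x)=\sX_a-\frac{|x-x_a|}{s_a},\qquad h=\max_ah_a,\qquad\chi_a=\max\{h_a-h+\delta,0\}.
	\]
	On $\bigcup_aB_a$ we have $h>-1$. So there $\chi_b$ vanishes outside $3B_b$, $|\nabla\chi_b|\le C/\rho$, and $\sum_b\chi_b\ge\delta$.

	By Proposition \ref{prop:fiber}(c), the set $S_j\cap\overline B_a$ has a $\rho_j$-net $Z_a$ with at most $C(t_{j-1}/t_j)^\alpha$ points. The balls of this net have radii at most $C\delta s_a$. Let $O_a$ be the intersection of their union with $B_a$, and call $b$ a neighbor of $a$ if $3B_b$ meets $B_a$.

	Suppose that $k+1$ of the functions $\chi_b$ are positive at a point of $O_a$. Then, for some $z\in Z_a$ and some $k+1$ neighbors $b$ of $a$, the numbers $h_b(z)$ lie in an interval of length $C\delta$. Let $\cE_a$ be the latter event. By \eqref{eq:k},
	\[
		\mathbb P(\cE_a)\le C(t_{j-1}/t_j)^\alpha\delta^k\le C(t_{j-1}/t_j)^{-1/2}\le Ct_{\min}^{-1/2}.
	\]
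	By Lemma \ref{lem:LLL}, we may fix the $\sX_a$ so that no $\cE_a$ occurs. Then at each point of the open neighborhood $O=\bigcup_aO_a$ of $S_j$, at most $k$ of the functions $\chi_a$ are positive.

	\emph{Step 2: a local primitive.} For $e\in\bB^n$ and $x\in O$, let
	\[
		p_e(x)=\frac{\sum_a\chi_a(x)(x_a+s_ae)}{\sum_a\chi_a(x)},\qquad H_e(x,\tau)=x+\tau(p_e(x)-x).
	\]
	The map $p_e$ is locally Lipschitz, with $|Dp_e|\le C'$ and $|p_e(x)-x|\le\rho(x)/20$. Its image lies in a finite union of simplices of dimension at most $k-1$. Hence $p_e^*\lambda=0$ for every smooth $k$-form $\lambda$.

	By mollification, we may assume that $\lambda$ is smooth and closed. As in Iwaniec--Lutoborski \cite{IL}, we average the homotopy formula. This gives $\lambda=d\Upsilon$ weakly in $O$, where
	\[
		\Upsilon=-\frac1{|\bB^n|}\int_{\bB^n}\int_0^1\iota_{\partial_\tau}H_e^*\lambda\,d\tau\,de.
	\]
	For fixed $x$ and $\tau>0$, the map $e\mapsto H_e(x,\tau)$ is a similarity onto a ball of radius at least $c\tau\rho(x)$ contained in $B(x,\tau\rho(x)/10)$. So on $O\cap B_a$ we have
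	\[
		|\Upsilon|\le C's_a\,\mathcal M(\mathbf 1_{20B_a}|\lambda|),
	\]
	where $\mathcal M$ is the Hardy--Littlewood maximal operator. As $n/k>1$,
	\[
		\norm{\Upsilon}_{L^{n/k}(O\cap B_a)}\le C's_a\norm{\lambda}_{L^{n/k}(20B_a)}.
	\]

	\emph{Step 3: integration by parts.} Let $\chi\in C_0^\infty(O)$ equal $1$ near $S_j$. The form $\phi\chi\Upsilon$ is bounded and compactly supported, and has a bounded weak differential. So $\int d(\phi\chi\Upsilon)\wedge\zeta=0$. Since $\zeta$ vanishes on $S_0\setminus S_j$, this reads
	\[
		\int\phi\,\lambda\wedge\zeta=-\int_{S_j}d\phi\wedge\Upsilon\wedge\zeta.
	\]
	H\"older's inequality on each $S_j\cap B_a$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
	Suppose that $H^k(\hat X;\R)\ne0$ for some $q<k\le m$. By Poincar\'e duality on $\hat X$, there are a closed $k$-form $\omega$ and a closed compactly supported $(m-k)$-form $\eta$ with $\int\omega\wedge\eta=1$. We apply the preceding results to $\Omega=\omega\wedge\eta$, choosing $C_0$ so that $|v|\le C_0$ on the support of $\eta$. The forms
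	\[
		\lambda=g^*\omega,\qquad\zeta=g^*\eta\wedge(w_j/t_j)^*\psi
	\]
	satisfy the hypotheses of Lemma \ref{lem:primitive}, and $\int\phi\,\lambda\wedge\zeta=I(w_j/t_j)$.

	On $20B_a$ we have $|v\circ g|\le4t_j+t_{j-1}\le C'$. So $g(20B_a)$ lies in a compact set independent of $T$ and $a$, and $|\omega|\le C'$ on this set. By \eqref{eq:fiber}, $\int_{20B_a}J\le Ct_{j-1}^n\le C'$. Hence \eqref{eq:pullback}, and Proposition \ref{prop:fiber}(b) for the index $j-1$, give
	\[
		\norm{\lambda}_{L^{n/k}(20B_a)}\le C',\qquad\norm{\zeta}_{L^{n/(n-k)}(B_a)}\le C'.
	\]
	The points $x_a$ form a $\rho_{j-1}$-separated subset of $S_{j-1}$. By Lemmas \ref{lem:degree} and \ref{lem:primitive} and by \eqref{eq:radii},
	\[
		cT^q\le I(w_j/t_j)\le C'(\log T)^C\,T^{q-1/2}.
	\]
	This is false for large $T$.
\end{proof}

\section{A mapping torus with distorted attaching class}\label{sect:manifold}

We turn to Theorem \ref{thm:example}. The notation of Sections \ref{sect:multiplicity}--\ref{sect:vanishing} is no longer in force.

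Let $F=\bS^7\times\bS^7$, and regard $\bS^7$ as the set of unit octonions. The maps $(x,y)\mapsto(xy,y)$ and $(x,y)\mapsto(x,xy)$ are diffeomorphisms of $F$. Their composition acts on $H_7(F)=\Z^2$ by a matrix $A$ with determinant $1$ and trace $3$. It therefore preserves orientation, and is isotopic to a diffeomorphism $\varphi$ which is the identity near a closed disk. Let $F_0\simeq\bS^7\vee\bS^7$ be the complement of the interior of this disk.

Let $\Delta=\bB^{11}\times\bB^2\subset\bT^{11}\times\bS^2$ be a product of closed disks, and fix $*\in\bS^2\setminus\bB^2$. Form the boundary connected sum $W$ of $\bT^{11}\times\bB^3$ and $F_0$ by gluing $\Delta$ to a hemisphere of $\partial F_0$. Identifying the other hemisphere with $\Delta$, we have $\partial W=\bT^{11}\times\bS^2$, and
\[
	V=W\cup(\bT^{11}\times\bB^3)\cong(\bT^{11}\times\bS^3)\#F.
\]
Extend $\varphi$ to $V$ by the identity, and let $X$ be its mapping torus. Then
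\[
	X=W_\varphi\cup(\bT^{12}\times\bB^3),
\]
where $W_\varphi$ is the mapping torus of $\varphi|_W$. Clearly $\pi_1(X)=\Z^{12}$. The universal cover of $X$ is homotopy equivalent to the connected sum of $\R^{11}\times\bS^3$ with one copy of $F$ for each point of $\Z^{11}$. In particular, its real cohomology in degree $7$ is non-zero.

Let $E$ be the mapping torus of $\varphi|_{F_0}$. Choose base points $o\in\bT^{11}$ and $o\in\partial F_0$, and let
\[
	Y=\bT^{12}\cup_{\bS^1\times\{o\}}E
\]
with its length metric. Fix a smooth map $c\colon\bT^{11}\to\bT^{11}$ homotopic to the identity with $c(\bB^{11})=\{o\}$, and set $\iota=\id\times c\colon\bT^{12}\to Y$. Fix also a $15$-form $\nu$ on $X$ with integral one which is supported in the interior of $\bT^{12}\times\bB^3$. We call a map $\bT^{12}\times\bS^2\to Y$ \emph{based} if it equals $\iota$ on $\bT^{12}\times\{*\}$.

\begin{lemma}\label{lem:distortion}
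	There are Lipschitz maps $i\colon Y\to W_\varphi$, $\sigma\colon\bT^{12}\times\bS^2\to Y$, and $\Xi\colon\bT^{12}\times\bB^3\to X$ with the following properties.
	\begin{enumerate}
		\item[(a)] The map $\sigma$ is based, $\Xi$ extends $i\circ\sigma$, and $\int\Xi^*\nu\neq0$.
		\item[(b)] For every integer $\ell\ge1$ there are an integer $d\ge2^\ell$ and a $C\ell^3$-Lipschitz map $\Psi\colon Y\to Y$ which is the identity on $\bT^{12}$, such that $\Psi\circ\sigma$ is based homotopic to $\sigma\circ\mu$. Here $\mu$ is the product of $\id_{\bT^{12}}$ and a self-map of $(\bS^2,*)$ of degree $d^3$, and $C$ does not depend on $\ell$.
	\end{enumerate}
\end{lemma}

\begin{proof}
	Define a map $W\to\bT^{11}\vee F_0$ as follows. On $\bT^{11}\times\bB^3$ it is $(x,z)\mapsto c(x)$. On $F_0$ it collapses the glued hemisphere to $o$, and is a deformation of the identity supported in a collar on which $\varphi=\id$. This is a homotopy equivalence commuting with $\varphi$. So it induces a homotopy equivalence $W_\varphi\to Y$. Let $i$ be a homotopy inverse.

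	Let $G$ be the group of homotopy classes of maps $\vartheta\colon\bS^1\times\Delta\to E$ which equal $(t,o)$ on $\bS^1\times\partial\Delta$. That is, $G=\pi_{13}(\Map(\bS^1,E))$, with the circle $\bS^1\times\{o\}$ as the base point. Extend such a map $\vartheta$ to $\bar\vartheta\colon\bT^{12}\times\bS^2\to Y$ by setting $\bar\vartheta(x,z)=\iota(x)$ outside $\bS^1\times\Delta$. Addition in $G$ may be performed in the factor $\bB^2$ of $\Delta$. Hence $\vartheta\mapsto\bar\vartheta$ induces a homomorphism
	\[
		G\to\pi_2(\Map(\bT^{12},Y),\iota).
	\]
	The restriction of $W_\varphi\to Y$ to the boundary has the form $\bar\vartheta_0$.

	The evaluation fibration gives an exact sequence
	\[
		\pi_{14}(E)\to G\to\pi_{13}(E).
	\]
	The universal cover of $E$ is homotopy equivalent to $\bS^7\vee\bS^7$. By the theorems of Hilton \cite{Hilton} and Serre, $\pi_{14}(E)$ is finite, and $\pi_{13}(E)$ is finitely generated with
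	\[
		\pi_{13}(E)\otimes\mathbb Q=\wedge^2\bigl(\pi_7(E)\otimes\mathbb Q\bigr)=\mathbb Q
	\]
	via Whitehead products. So $G$ is finitely generated. Moreover, a self-map of $E$ which fixes the circle pointwise acts on $G\otimes\mathbb Q$ by its determinant on $\pi_7(E)=\Z^2$.

	Let $e$ be the order of the torsion subgroup of $G$, and let $\sigma=\bar\vartheta$ with $[\vartheta]=e[\vartheta_0]$. In $W_\varphi$, the map $i\circ\sigma$ is homotopic to the inclusion of the boundary, precomposed with a map of degree $e$ in the factor $\bS^2$. As $\nu$ vanishes on $W_\varphi$, there is an extension $\Xi$ with $\int\Xi^*\nu=\pm e$. This proves (a).

	For (b), let $E^+$ consist of two copies of $E$ whose circles are joined by an annulus $\bS^1\times[0,1]$. Then $\pi_7(E^+)=\pi_7(E)\oplus\pi_7(E)$ as a module over $\pi_1=\Z$, and a generator of $\pi_1$ acts on $\pi_7(E)$ by $A$. Up to homotopy, $E$ is obtained from the circle by attaching two $7$-cells, which generate this module, and two $8$-cells, which impose its relations. Hence the diagonal homomorphism is induced by a Lipschitz map $E\to E^+$ which is the identity onto the first circle.

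	Follow this fixed map by the map $E^+\to E$ which is the identity on both copies and is $(t,s)\mapsto t+\ell s$ on the annulus. The composition is $C\ell$-Lipschitz and fixes the circle pointwise. It acts on $\pi_7(E)$ by $1+A^{\pm\ell}$, whose determinant is
	\[
		d=2+\tr A^\ell\ge2^\ell.
	\]
	Let $\Psi$ be its third iterate, extended to $Y$ by the identity. Then $\Psi_*[\vartheta_0]-d^3[\vartheta_0]$ is a torsion element, so $\Psi_*[\vartheta]=d^3[\vartheta]$. Applying the homomorphism $\vartheta\mapsto\bar\vartheta$ gives (b).
\end{proof}

\section{Lipschitz maps of positive asymptotic degree}\label{sect:wrapping}

We regard $\iota$ and $\sigma$ as periodic maps on $\R^{12}$ and $\R^{12}\times\bS^2$. Let $\Sigma_R$ denote $\R^{12}\times\bS^2$ with the product metric in which the sphere has radius $R$. A self-map of $\R^{12}\times\bS^2$ is \emph{based} if it fixes $\R^{12}\times\{*\}$ pointwise, and \emph{periodic} if it commutes with a lattice of translations of $\R^{12}$.

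Iterating $\Psi$ increases derivatives in all directions. In the directions of $\bS^2$ we can compensate by enlarging the sphere. In the directions of $\R^{12}$ we use a coil, in the spirit of Nash's spirals \cite{Nash}.

\begin{lemma}\label{lem:coil}
	For every $\Lambda\ge2$ there are $R\in[\Lambda,C\Lambda^{13}]$ and a smooth based periodic map $\Phi=(s,\zeta)\colon\Sigma_R\to\Sigma_1$ which is locally $\Lambda^{-1}$-Lipschitz on the open set $\{\zeta\ne*\}$. Moreover, $\Phi$ is joined to the identity by a based periodic Lipschitz homotopy.
\end{lemma}

\begin{proof}
	Write $\bS^2=\C\cup\{\infty\}$ with $*=\infty$. Let $b\colon\bS^2\to\bS^2$ be a smooth map of degree one with $b(z)=\infty$ for $|z|\ge1/2$. For $(t,z)\in\R\times\bS^2$, set $\zeta_0(t,z)=b(z-e^{2\pi it})$. For $|z-e^{2\pi it}|\le1/2$, set
	\[
		s_0(t,z)=t+\frac1{2\pi}\Arg(ze^{-2\pi it}).
	\]
	Extend $s_0-t$ to a smooth function which is $1$-periodic in $t$ and vanishes near $z=\infty$. On $\{\zeta_0\ne*\}$ we have $\partial_ts_0=0$. The map $(s_0,\zeta_0)$ is based and periodically homotopic to the identity: deform $s_0$ linearly to $t$, shrink $e^{2\pi it}$ to $0$, and deform $b$ to the identity.

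	Let $L$ be a large integer. For $1\le l\le12$, let $\Gamma_l$ replace the coordinates $(x_l,z)$ by
	\[
		\bigl(L^ls_0(L^{-l}x_l,z),\ \zeta_0(L^{-l}x_l,z)\bigr)
	\]
	and keep the others. Set $\Phi=\Gamma_1\circ\dots\circ\Gamma_{12}$. At a point where $\zeta\neq*$, all the intermediate sphere coordinates differ from $*$.

	Take a tangent vector $(\dot x,\dot z)$ at such a point, and measure sphere components in the unit sphere. Let $\dot z_{12}=\dot z$, and let $\dot z_{l-1}$ be the sphere component after $\Gamma_l$ has been applied. Then $|\dot z_{l-1}|\le C(L^{-l}|\dot x|+|\dot z_l|)$, and therefore
	\[
		|\dot z_l|\le C(L^{-l-1}|\dot x|+|\dot z|),\qquad0\le l\le12.
	\]
	Since $\partial_ts_0=0$, the $x_l$-component of the image vector is at most $CL^l|\dot z_l|$. Altogether,
	\[
		|D\Phi(\dot x,\dot z)|\le CL^{-1}(|\dot x|+L^{13}|\dot z|).
	\]
	It remains to take $L$ to be a large fixed multiple of $\lceil\Lambda\rceil$, and $R=L^{13}$.
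\end{proof}

Apply Lemma \ref{lem:coil} with $\Lambda=\max\{2,\Lip\Psi\}$. Then $R\le C\ell^{39}$, while $d\ge2^\ell$. So we may fix $\ell$ and an integer $Q$ with
\[
	2R\le Q<d.
\]
From now on, constants may depend on these choices.

\begin{lemma}\label{lem:levels}
	There are based maps $\sigma_j\colon\R^{12}\times\bS^2\to Y$, $j\ge0$, with $\sigma_0=\sigma$, and based homotopies $H_j$ from $\sigma_j\circ\mu$ to $\sigma_{j+1}$, parametrized by $[0,1]$. All of them are $C$-Lipschitz in $x\in\R^{12}$, and $CQ^j$-Lipschitz in the remaining variables.
\end{lemma}

\begin{proof}
	Let $\Phi_j=(s_j,\zeta_j)\colon\Sigma_{R^{j+1}}\to\Sigma_{R^j}$ be the conjugate of $\Phi$ by the scaling $x\mapsto R^jx$. It has the same local and global Lipschitz constants as $\Phi\colon\Sigma_R\to\Sigma_1$. Set $L_0=\Lip\iota\cdot\Lip\Phi+\Lip\sigma$. We use the following observation:
	\begin{quote}
		$(\dagger)$ if $P\colon\Sigma_{R^j}\to Y$ is based and $L$-Lipschitz with $L\ge L_0$, then so is $\Psi\circ P\circ\Phi_j\colon\Sigma_{R^{j+1}}\to Y$.
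	\end{quote}
	Indeed, on $\{\zeta_j\ne*\}$ the composition is locally $L$-Lipschitz, as $\Lip\Psi\le\Lambda$. On the closed complement it equals the $L_0$-Lipschitz map $\iota\circ s_j$. To conclude, split a minimizing geodesic at its first and last points in the complement. Since $R\ge\Lambda$, the same argument applies to based homotopies if the time interval is stretched by the factor $R$.

	Define $\sigma_{j+1}=\Psi\circ\sigma_j\circ\Phi_j$. By $(\dagger)$, the map $\sigma_j$ is $L_0$-Lipschitz on $\Sigma_{R^j}$.

	Both $\Phi_0\circ\mu$ and $\mu\circ\Phi_1$ are based and periodically homotopic to $\mu$. Fix a based Lipschitz homotopy $K_0$ from the first to the second. By rescaling, we get homotopies
	\[
		K_j\colon\Sigma_{R^{j+2}}\times[0,R^{j+2}]\to\Sigma_{R^j}
	\]
	from $\Phi_j\circ\mu$ to $\mu\circ\Phi_{j+1}$, with a Lipschitz constant independent of $j$. By Lemmas \ref{lem:distortion} and \ref{lem:coil}, there is also a based Lipschitz homotopy $H_0\colon\Sigma_R\times[0,R]\to Y$ from $\sigma\circ\mu$ to $\sigma_1$. Choose $L_1\ge L_0$ which bounds the Lipschitz constants of $H_0$ and of all the maps $\Psi\circ\sigma_j\circ K_j$.

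	Suppose that $H_j$ is an $L_1$-Lipschitz map on $\Sigma_{R^{j+1}}\times[0,(j+1)R^{j+1}]$. The homotopy $\Psi\circ\sigma_j\circ K_j$ joins $\sigma_{j+1}\circ\mu$ to $\Psi\circ\sigma_j\circ\mu\circ\Phi_{j+1}$. The homotopy $\Psi\circ H_j(\Phi_{j+1}(\cdot),\cdot/R)$ joins the latter map to $\sigma_{j+2}$. By $(\dagger)$, their concatenation $H_{j+1}$ is $L_1$-Lipschitz on $\Sigma_{R^{j+2}}\times[0,(j+2)R^{j+2}]$.

	Finally, reparametrize each $H_j$ by $[0,1]$, and note that $(j+1)R^{j+1}\le CQ^j$.
\end{proof}

\begin{prop}\label{prop:cubes}
	There are integers $a_j\to\infty$ and maps $f_j\colon[0,a_j]^{15}\to X$ with $\Lip f_j\le C$ and $|\int f_j^*\nu|\ge ca_j^{15}$.
\end{prop}

\begin{proof}
	Fix a Lipschitz map
	\[
		\kappa\colon\partial([0,\infty)^3)\cup\bigl([0,\infty)^3\setminus[0,1)^3\bigr)\to\bS^2
	\]
	which equals $*$ outside $[0,1)^3$ and has degree one on $\partial([0,1]^3)$. Let $a_0=1$ and $a_{j+1}=da_j+(Q+d)Q^j$. Since $Q<d$, we have $Q^j\le a_j\le Cd^j$. We construct uniformly Lipschitz maps $f_j\colon\R^{12}\times[0,a_j]^3\to X$ with the boundary values
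	\begin{equation}\label{eq:boundary}
		f_j(x,z)=i\bigl(\sigma_j(x,\kappa(z/Q^j))\bigr),\qquad z\in\partial([0,a_j]^3).
	\end{equation}
	For $f_0$ we take $\Xi$, precomposed with a Lipschitz extension $[0,1]^3\to\bB^3$ of $\kappa$.

	Let $P$ be the cube $[0,Q+2d]^3$ with the $d^3$ open holes $p+(0,1)^3$ removed, where $p\in\{Q,Q+2,\dots,Q+2d-2\}^3$. Let $P'$ be obtained from $P$ by removing a thin collar of the outer boundary. We identify the collar with $\partial([0,Q+2d]^3)\times[0,1]$, where time $1$ is the outer boundary.

	Prescribe a map $\partial P'\to\bS^2$ by $\kappa(z-p)$ on the boundaries of the holes, and by $\mu(\kappa(z/Q))$ on the outer component. Its total degree is zero, so by Hopf's theorem it extends to a Lipschitz map $\pi\colon P'\to\bS^2$. Define $G_j\colon\R^{12}\times P\to Y$ by $\sigma_j(x,\pi(z))$ on $P'$, and by $H_j(x,\kappa(z/Q),\tau)$ at the point $(z,\tau)$ of the collar. By Lemma \ref{lem:levels}, $G_j$ is $C$-Lipschitz in $x$ and $CQ^j$-Lipschitz in the variable of $P$.

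	Divide $[0,a_{j+1}]$ into an initial gap of length $Q^{j+1}$, followed by $d$ blocks of length $a_j$, each followed by a gap of length $Q^j$. Define a $Q^{-j}$-Lipschitz map $\lambda_j\colon[0,a_{j+1}]\to[0,Q+2d]$ with $\lambda_j(0)=0$ as follows. It has slope $Q^{-j}$ on the gaps and on the initial segment of length $Q^j$ of each block, and it is constant on the rest of each block. Then $\lambda_j^{\times3}$ maps the complement of the $d^3$ open product blocks into $P$.

	Let $f_{j+1}$ be a translate of $f_j$ on each product block, and set
	\[
		f_{j+1}(x,z)=i\bigl(G_j(x,\lambda_j^{\times3}(z))\bigr)
	\]
	elsewhere. Since $\kappa=*$ outside $[0,1)^3$, the two definitions agree on the boundaries of the blocks, and \eqref{eq:boundary} holds for $j+1$. The new part has a Lipschitz constant independent of $j$. Hence the maps $f_j$ are uniformly Lipschitz.

	The form $f_j^*\nu$ vanishes outside $d^{3j}$ translates of the domain of $f_0$. So its integral over $[0,a_j]^{15}$ has absolute value $a_j^{12}d^{3j}|\int\Xi^*\nu|\ge ca_j^{15}$.
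\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
	It remains to show that $M=X\times\bT^N$ is elliptic. Let $n=15+N$, and normalize $M$ to have volume one. Take the product of $f_j$ with the projection $[0,a_j]^N\to\bT^N$. The product of $\nu$ and $\vol_{\bT^N}$ is cohomologous to $\vol_M$. By Stokes' theorem, replacing it by $\vol_M$ changes the integral by $O(a_j^{n-1})$.

	Identify cubes with balls by a uniformly bilipschitz map, reversing the orientation if necessary. We get uniformly Lipschitz maps $h_j\colon\overline B(0,R_j)\to M$ with $R_j\to\infty$ and $\int h_j^*\vol_M\ge cR_j^n$. Pass to a subsequence with $R_1\ge1$ and $R_{j+1}/R_j\ge10j$, and set $R_0=0$.

	Define $f\colon\R^n\to M$ on three kinds of annuli. For $3R_{j-1}\le|x|\le R_j$, precompose $h_j$ with the radial map which is affine in $|x|$, sends the inner sphere to $0$, and fixes the outer sphere. For $R_j\le|x|\le2R_j$, set $f(x)=h_j((2R_j-|x|)x/|x|)$. For $2R_j\le|x|\le3R_j$, follow a minimizing geodesic from $h_j(0)$ to $h_{j+1}(0)$, parametrized affinely by $|x|$. Then $f$ is Lipschitz, and
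	\[
		\int_{B(0,R_j)}f^*\vol_M\ge cR_j^n-CR_{j-1}^n.
	\]
	Thus $f$ has positive asymptotic degree.
\end{proof}

This also finishes the proof of Theorem \ref{thm:main}.

\section{Homology and the fundamental group}\label{sect:homology}

\begin{proof}[Proof of Corollary \ref{cor:homology}]
	The map $V\to\bT^{11}\times\bS^3$ which collapses $F_0$ is invariant under $\varphi$. So it induces a map $X\to\bT^{12}\times\bS^3$, which is an isomorphism on fundamental groups. We have
	\[
		H_*(V;\Z)=H_*(\bT^{11}\times\bS^3;\Z)\oplus H_7(F;\Z),
	\]
	and $\varphi$ acts on this sum by $\id\oplus A$. Since $\det(A-1)=-1$, the second summand does not contribute to the Wang sequence of $X$. Hence the map is an isomorphism on integral homology. The same is true of its product with the identity of $\bT^{n-15}$, which is a map
	\[
		M=X\times\bT^{n-15}\to M'=\bT^{n-3}\times\bS^3.
	\]
	A piecewise linear branched covering $\bT^3\to\bS^3$ gives a branched covering $\bT^n\to M'$. Its lift to $\R^n$ is both quasiregular and Lipschitz of positive asymptotic degree. By Theorems \ref{thm:vanishing} and \ref{thm:example}, the manifold $M$ is elliptic but not quasiregularly elliptic.
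\end{proof}

\begin{thebibliography}{99}

\bibitem{AS}
N.~Alon and J.~H. Spencer, \emph{The probabilistic method}, 4th ed., Wiley, 2016.

\bibitem{BGM}
A.~Berdnikov, L.~Guth, and F.~Manin, \emph{Degrees of maps and multiscale geometry}, Forum Math. Pi \textbf{12} (2024), e2.

\bibitem{BM}
A.~Berdnikov and F.~Manin, \emph{Scalable spaces}, Invent. Math. \textbf{229} (2022), 1055--1100.

\bibitem{BH}
M.~Bonk and J.~Heinonen, \emph{Quasiregular mappings and cohomology}, Acta Math. \textbf{186} (2001), 219--238.

\bibitem{BPC}
M.~Bonk and P.~Poggi-Corradini, \emph{The Rickman--Picard theorem}, Ann. Acad. Sci. Fenn. Math. \textbf{44} (2019), 615--633.

\bibitem{Gromov}
M.~Gromov, \emph{Metric structures for Riemannian and non-Riemannian spaces}, Progress in Mathematics 152, Birkh\"auser, 1999.

\bibitem{Guth}
L.~Guth, \emph{Volumes of balls in Riemannian manifolds and Uryson width}, J. Topol. Anal. \textbf{9} (2017), 195--219.

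\bibitem{HP}
S.~Heikkil\"a and P.~Pankka, \emph{De Rham algebras of closed quasiregularly elliptic manifolds are Euclidean}, Ann. of Math. (2) \textbf{201} (2025), 459--488.

\bibitem{Hilton}
P.~J. Hilton, \emph{On the homotopy groups of the union of spheres}, J. London Math. Soc. \textbf{30} (1955), 154--172.

\bibitem{IL}
T.~Iwaniec and A.~Lutoborski, \emph{Integral estimates for null Lagrangians}, Arch. Rational Mech. Anal. \textbf{125} (1993), 25--79.

\bibitem{KP}
I.~Kangasniemi and P.~Pankka, \emph{Uniform cohomological expansion of uniformly quasiregular mappings}, Proc. London Math. Soc. \textbf{118} (2019), 701--728.

\bibitem{LP}
R.~Luisto and P.~Pankka, \emph{Rigidity of extremal quasiregularly elliptic manifolds}, Groups Geom. Dyn. \textbf{10} (2016), 723--732.

\bibitem{Manin}
F.~Manin, \emph{Volume distortion in homotopy groups}, Geom. Funct. Anal. \textbf{26} (2016), 607--679.

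\bibitem{MP}
F.~Manin and E.~Prywes, \emph{On elliptic and quasiregularly elliptic manifolds}, arXiv:2410.19121.

\bibitem{Martio}
O.~Martio, \emph{A capacity inequality for quasiregular mappings}, Ann. Acad. Sci. Fenn. Ser. A I \textbf{474} (1970), 1--18.

\bibitem{MPX}
G.~L. Miller, R.~Peng, and S.~C. Xu, \emph{Parallel graph decompositions using random shifts}, Proc. 25th ACM Symposium on Parallelism in Algorithms and Architectures, 2013, 196--203.

\bibitem{Nash}
J.~Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. (2) \textbf{60} (1954), 383--396.

\bibitem{Prywes}
E.~Prywes, \emph{A bound on the cohomology of quasiregularly elliptic manifolds}, Ann. of Math. (2) \textbf{189} (2019), 863--883.

\bibitem{Rickman}
S.~Rickman, \emph{Quasiregular mappings}, Springer, 1993.

\bibitem{VSC}
N.~Th. Varopoulos, L.~Saloff-Coste, and T.~Coulhon, \emph{Analysis and geometry on groups}, Cambridge University Press, 1992.

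\end{thebibliography}

\end{document}
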